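\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\C\mathrm{P}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\conto}{\mathrm{Cont}_0}
\newcommand{\spec}{\mathrm{Spec}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exs}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}

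\title{Contact non-squeezing in all closed prequantizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the non-squeezing theorem of Eliashberg, Kim and Polterovich holds in every prequantization of every closed integral symplectic manifold. If the fibres have length one and $j$ is a positive integer, the lift of a ball of capacity greater than $j$ cannot be contactly squeezed into the lift of a compact set of displacement energy less than $j$. Nothing is assumed about orderability, exact fillings, monotonicity or the Euler class. This gives a contact counterpart of the Lalonde--McDuff theorem and proves a conjecture of Arlove in a stronger form. The obstruction is an integer valued contact capacity, built from a min-max spectral selector on the associated negative line bundle.
\end{abstract}

\maketitle

\section{Introduction}

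Gromov \cite{Gro} proved that a Euclidean ball has no symplectic embedding into a thinner cylinder. Lalonde and McDuff \cite{LM} then showed that the same is true of the cylinder over an arbitrary closed symplectic manifold.

The contact counterpart of the first result is due to Eliashberg, Kim and Polterovich \cite{EKP}. In the prequantization $\R^{2n}\times\R/\Z$, no compactly supported contact isotopy takes the lift of a ball into the lift of a thinner cylinder if an integer separates their capacities. Sandon \cite{San} gave another approach, Chiu \cite{Chiu} and Fraser \cite{Fra} removed the integer when the target is a ball of capacity at least one, and Albers and Merry \cite{AM} treated prequantizations of other Liouville manifolds. For closed prequantizations, Arlove \cite{Arl} obtained non-squeezing in lens spaces and in cyclic quotients of strongly orderable prequantizations, and he conjectured that orderability is enough. The survey \cite{UljS} also reports work in progress, by Albers--Shelukhin--Zapolsky and by Dimitroglou Rizell--Sullivan, on certain classes of closed bases.

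This paper gives the contact counterpart of the second result: non-squeezing holds in every closed prequantization.

\subsection{Non-squeezing in closed prequantizations}

Let $(W,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq2$ and let $\T^1:=\R/\Z$. A \emph{prequantization} of $(W,\omega)$ is a principal $\T^1$-bundle $p:M\to W$ with a connection form $\alpha$ such that $\ud\alpha=p^*\omega$. Then $\xi:=\ker\alpha$ is a contact structure, and the flow $(\phi_\alpha^t)$ of the Reeb vector field $R_\alpha$ is the circle action.

A set $U_1\subset M$ can be \emph{contactly squeezed} into $U_2\subset M$ if $\psi(U_1)\subset U_2$ for some $\psi$ in the group $\conto(M,\xi)$ of contactomorphisms contact isotopic to the identity. We write $B^{2n}(A):=\{z\in\C^n\mid\pi|z|^2<A\}$ for the ball of capacity $A$, with the symplectic form $\ud\lambda_0$, where $\lambda_0:=\frac12\sum(x_i\ud y_i-y_i\ud x_i)$. The displacement energy $e(Q)\in[0,+\infty]$ of a compact set $Q\subset W$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,\ud t$ over the Hamiltonians $H$ whose time one map takes $Q$ off itself.

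\begin{thm}\label{thm:main}
Let $p:M\to W$ be any prequantization of any closed connected symplectic manifold. Let $\Psi:B^{2n}(A)\hookrightarrow W$ be a symplectic embedding and $V\subset W$ a subset. Suppose that some $j\in\N_{>0}$ satisfies
\[
A>j>e(Q)\qquad\text{for every compact set }Q\subset V.
\]
Then $p^{-1}(\Psi(B^{2n}(A)))$ cannot be contactly squeezed into $p^{-1}(V)$.
\end{thm}

\begin{rem}\
\begin{enumerate}
\item The theorem concerns balls whose capacity exceeds the length of the fibres, and this threshold cannot be lowered. For $n\geq2$ and $A<1$ the lift of $B^{2n}(A)$ to $\R^{2n}\times\T^1$ can be squeezed into the lift of an arbitrarily small ball \cite{EKP}. The isotopy has compact support, so it also exists over a large torus.
\item Take the identity as contactomorphism and replace $\omega$ by $k\omega$. As $k\to\infty$ one recovers, for integral $\omega$, the sharp energy-capacity inequality for balls \cite{Ush}. Theorem \ref{thm:main} says that the integer part of this inequality survives all contact isotopies.
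\end{enumerate}
\end{rem}

\subsection{Non-squeezing into balls and cylinders}

For $k\in\N_{>0}$ let $p_k:M_k:=M/\Z_k\to W$ be the quotient by the subgroup of order $k$ of $\T^1$.

\begin{cor}\label{cor:arlove}
Let $\Psi_1:B^{2n}(A_1)\hookrightarrow W$ and $\Psi_2:B^{2n}(A_2')\hookrightarrow W$ be symplectic embeddings and let $0<3A_2<A_2'$. If $A_1>j/k\geq A_2$ for some $j,k\in\N_{>0}$, then $p_k^{-1}(\Psi_1(B^{2n}(A_1)))$ cannot be contactly squeezed into $p_k^{-1}(\Psi_2(B^{2n}(A_2)))$ in $M_k$.
\end{cor}

Up to a normalization factor $2\pi$, this is \cite[Thm 1.1]{Arl} when $M$ is the standard sphere, and \cite[Thm 1.3]{Arl} when $M$ is strongly orderable and $A_1\leq1$. The case where $M$ is orderable in the sense of \cite{EP} and $A_1\leq1$ is the conjecture in \cite[Rem. 1.4 (3)]{Arl}. Thus the conjecture is true, and both of these hypotheses can be dropped.

The next statement has exactly the form of the Lalonde--McDuff theorem.

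\begin{cor}\label{cor:cylinder}
Let $\Psi:B^{2n+2}(A)\hookrightarrow W\times\C$ be a symplectic embedding and $j<A$ a positive integer. No compactly supported contact isotopy of $(M\times\C,\ker(\alpha+\lambda_0))$ takes the lift of $\Psi(B^{2n+2}(A))$ into $M\times B^2(j)$.
\end{cor}

Since the fibres may be contractible, we also get non-squeezing of smooth balls. Uljarevi\'c \cite{Ulj} discovered this phenomenon on some exotic contact spheres.

\begin{cor}\label{cor:smooth}
Suppose that $M$ is simply connected, that $\dim M\geq5$ and that $W$ contains a symplectic ball of capacity greater than $1$. Then some smoothly embedded closed ball in $M$ cannot be contactly squeezed into any open set contactomorphic to the standard $\R^{2n+1}$.
\end{cor}

\begin{exs}\
\begin{enumerate}
\item Let $W=S^2\times S^2$, with factors of coprime integer areas $2\leq a<b$. It contains $B^4(a)$, and its prequantization is simply connected. So Theorem \ref{thm:main} applies with $j=1,\dots,a-1$, and Corollary \ref{cor:smooth} applies too. This contact manifold is not a quotient $M_k$ with $k\geq2$.
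\item The standard sphere is the prequantization of $\CP^n$ with lines of area $1$. This base contains no ball of capacity greater than $1$, which is why the flexibility of the sphere does not contradict Theorem \ref{thm:main}.
\end{enumerate}
\end{exs}

\subsection{Discussion}

The capacities of \cite{San,AM,Arl} come from monotone spectral selectors for contactomorphisms. Such selectors force orderability, so they cannot exist on all prequantizations. We work instead with Hamiltonians on the symplectization which are compactly supported in the cone over an open set $U\subset M$, as in \cite{Ulj}. We ask whether one of them can outweigh $j$ full turns of the Reeb flow. Full turns commute with every contactomorphism, so the answer is a contact invariant of $U$. This use of periodicity goes back to \cite{EKP,San}.

The comparison is made with a spectral selector on the negative line bundle $E\to W$ that fills $M$. The difficulty is that Floer curves can cross the zero section along the fibres of $E$, and such curves destroy the estimate we need as soon as one full turn is reached. We therefore allow a curve to meet the zero section with multiplicity $m$ only at points of $W$ that lie on a holomorphic sphere of area at most $m$. This condition is closed under Gromov limits. At the centre of a ball of capacity $A$ it forbids all multiplicities below $A$, and this takes the place of orderability.

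The selector is defined by a min-max modelled on that of Abbondandolo, Haug and Schlenk \cite{AHS}; see also \cite{Hut}. No Floer homology is constructed. Virtual techniques enter at one point only: we quote from Li and Ruan \cite{LR} the existence of genus zero relative Gromov--Witten invariants (Theorem \ref{thm:LR}). No degeneration formula is used. For Arlove's conjecture itself, ordinary Gromov--Witten invariants suffice (Remark \ref{rem:absolute}). We do not address whether the integer $j$ can be removed from Corollary \ref{cor:arlove}, as it is in \cite{Chiu,Fra}.

\subsection*{Organization of the paper}
Section \ref{sec:planes} introduces the Floer planes and proves their compactness and existence. Section \ref{sec:selector} constructs the spectral selector. In Section \ref{sec:capacity} we define the contact capacity, state its properties and derive from them the results above. The upper bound for the capacity is proved in Section \ref{sec:energy} and the lower bound in Section \ref{sec:lower}.

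\section{Floer planes}\label{sec:planes}

\subsection{Conventions and definitions}

Let $E$ be the quotient of $M\times\C$ by $(\phi^t_\alpha(x),\sigma)\sim(x,e^{2\pi it}\sigma)$. It is a complex line bundle over $W$ with first Chern class $-[\omega]$. We denote its projection again by $p$ and its zero section by $Z\simeq W$. Put $r:=1+|\sigma|^2$ and identify $M\times(1,+\infty)$ with $E\setminus Z$ by $(x,r)\mapsto[x,\sqrt{r-1}]$. With $\lambda:=r\alpha$, the form
\[
\Omega:=\ud\lambda=p^*\omega+\ud(|\sigma|^2\alpha)
\]
extends to a symplectic form on $E$ with integral periods. Hamiltonian vector fields are defined by $\Omega(X_F,\cdot)=-\ud F$, so that $X_r=R_\alpha$. Their flows are written $(\phi_F^t)$.

An $\omega$-compatible almost complex structure $J_W$ determines an $\Omega$-compatible almost complex structure $J$ on $E$. It is $i$ on the fibres and the lift of $J_W$ on the horizontal distribution. The projection $p$ is holomorphic, and
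\begin{equation}\label{eq:ell}
-\ud\ell\circ J=\alpha,\qquad\text{where }\ell:=\tfrac1{2\pi}\log|\sigma|.
\end{equation}
Hence $-\ud(\ud r\circ J)=4\pi\,\ud(|\sigma|^2\alpha)$ is non-negative on complex lines, that is, $r$ is plurisubharmonic. In particular $r$ is constant on every $J$-holomorphic sphere. As $\Omega$ is exact on $E\setminus Z$, \emph{every non-constant $J$-holomorphic sphere in $E$ lies in $Z$}.

Let $S$ be a compact Riemann surface and $u:S\to E$ a smooth map. Suppose that $u^{-1}(Z)$ is a finite set of interior points, near which $u$ is holomorphic. We write $m_w(u)$ for the local intersection number of $u$ and $Z$ at $w$. It is positive if $u(w)\in Z$ and zero otherwise. Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\int_Su^*\Omega+\sum_{w\in S}m_w(u)=\int_{\partial S}u^*\lambda .
\end{equation}

Let $\cH$ be the space of smooth functions $F:\T^1\times E\to\R$ such that all the $X_{F_t}$ vanish outside one compact subset of $E\setminus Z$. So $F_t$ is constant near $Z$ and near infinity. The action of a loop $x$ in $E\setminus Z$ is
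\[
\cA_F(x):=\int_0^1F_t(x(t))\,\ud t-\int x^*\lambda ,
\]
and we put
\[
\spec(F):=\{\cA_F(x)\mid x\text{ is a $1$-periodic orbit of $F$ in }E\setminus Z\}+\Z .
\]

\begin{lem}\label{lem:spectrum}
For all $F\in\cH$ the set $\spec(F)$ is closed and nowhere dense.
\end{lem}

\begin{proof}
The function $f(x):=\int_0^1(F_t-\lambda(X_{F_t}))(\phi^t_F(x))\,\ud t$ on $E\setminus Z$ satisfies $\ud f=\lambda-(\phi_F^1)^*\lambda$. The actions are its values at the fixed points of $\phi_F^1$. They form a compact set, because $f$ is constant on each end of $E\setminus Z$. Choose a function $g$ on $(E\setminus Z)^2$ that vanishes on the diagonal and has differential $\mathrm{pr}_1^*\lambda-\mathrm{pr}_2^*\lambda$ at the points of the diagonal. Every action is a critical value of $x\mapsto f(x)-g(x,\phi_F^1(x))$, and we conclude by Sard's theorem.
\end{proof}

A \emph{datum} for $F\in\cH$ is a triple $\cD=(J_W,G,q)$ consisting of an $\omega$-compatible $J_W$, a point $q\in E\setminus Z$ and a smooth function $G:\R\times\T^1\times E\to\R$. We require that $G_s=0$ for $s\leq0$, that $G_s=F$ for large $s$, and that all the $X_{G_{s,t}}$ vanish outside one compact subset of $E\setminus Z$. Write $w=e^{2\pi(s+it)}$ and $D_s:=\{|w|\leq e^{2\pi s}\}$. We consider smooth maps $u:\C\to E$ such that
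\begin{equation}\label{eq:floer}
\partial_su+J(\partial_tu-X_{G_{s,t}}(u))=0,\qquad u(0)=q .
\end{equation}
Near $u^{-1}(Z)$ such a map is a holomorphic section of the holomorphic line bundle $(p\circ u)^*E$. Since $q\notin Z$, the set $u^{-1}(Z)$ is discrete. Put
\[
a_s(u):=\int_0^1G_{s,t}(u(s,t))\,\ud t-\int_{D_s}u^*\Omega-\sum_{w\in D_s}m_w(u).
\]
By \eqref{eq:stokes} this equals $\cA_{G_s}(u(s,\cdot))$ whenever $u(\partial D_s)$ avoids $Z$. Equation \eqref{eq:floer} gives $\Omega(\partial_su,\partial_tu)-\ud G_{s,t}(\partial_su)=|\partial_su|^2$. So for $-\infty\leq s_0\leq s_1$ we have
\begin{equation}\label{eq:energy}
a_{s_0}(u)-a_{s_1}(u)=\int_{s_0}^{s_1}\!\!\int_0^1\Big(|\partial_su|^2-(\partial_sG)(u)\Big)\ud t\,\ud s+\sum_{w\in D_{s_1}\setminus D_{s_0}}m_w(u),
\end{equation}
with $a_{-\infty}(u)=0$. In particular $a_s(u)$ is non-increasing for large $s$. We denote its limit by $a(u)\in\R\cup\{-\infty\}$.

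\begin{definition}\label{def:plane}
A \emph{$\cD$-plane} is a solution $u$ of \eqref{eq:floer} with relatively compact image, such that $a(u)>-\infty$ and such that
\begin{itemize}
\item[$(\ast)$] for every $w\in u^{-1}(Z)$, the point $u(w)\in Z\simeq W$ lies on a non-constant $J_W$-holomorphic sphere of area at most $m_w(u)$.
\end{itemize}
\end{definition}

\begin{lem}\label{lem:limit}
Let $\cD$ be a datum for $F$ and $u$ a $\cD$-plane.
\begin{enumerate}
\item If $r(q)\leq r_+$ and $X_G=0$ on $\{r\geq r_+\}$, then $r\circ u\leq r_+$.
\item For some sequence $s_\nu\to+\infty$ the loops $u(s_\nu,\cdot)$ converge uniformly to a $1$-periodic orbit $x$ of $F$. If $x$ lies in $E\setminus Z$ then $a(u)=\cA_F(x)$. In all cases $a(u)\in\spec(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\max(r\circ u,r_+)$ is bounded and subharmonic on $\C$, hence constant. This proves (1).

By \eqref{eq:energy} the integral of $|\partial_su|^2$ is finite. So $\partial_tu-X_F(u)$ tends to $0$ in $L^2(\T^1)$ along some sequence $s_\nu\to+\infty$. By the Arzel\`a--Ascoli theorem a subsequence of the loops converges uniformly, and therefore in $W^{1,2}$, to a $1$-periodic orbit $x$. If $x$ lies in $E\setminus Z$ then $a_{s_\nu}(u)\to\cA_F(x)$. Otherwise $x$ is a point of $Z$. Then $\int_{D_{s_\nu}}u^*\Omega$ differs by $o(1)$ from the area of a sphere, which is an integer. Hence $a(u)\in\int_0^1F_t(x)\,\ud t+\Z$, and the integral is the action of the constant orbits near $Z$.
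\end{proof}

\subsection{Compactness}

Fix a smooth non-decreasing function $\beta:\R\to[0,1]$ equal to $0$ for $s\leq0$ and to $1$ for $s\geq1$.

\begin{prop}\label{prop:compact}
Let $F,F'\in\cH$ and let $\cD=(J_W,G,q)$ be a datum for $F$. For $\nu\in\N$ consider the datum for $F'$ given by
\[
\cD_\nu:=(J_W,G^\nu,q),\qquad G^\nu_s:=G_s+\beta(s-\nu)(F'-F).
\]
Suppose that $a_0\in\R$ and that for every $\nu$ there is a $\cD_\nu$-plane $u_\nu$ with $a(u_\nu)\geq a_0$. Then there is a $\cD$-plane $u$ with
\[
a(u)\geq a_1:=a_0+\int_0^1\min(F_t-F'_t)\,\ud t .
\]
\end{prop}

\begin{proof}\

\textbf{Step 1: The limit map.}
Choose $s_*$ with $G_s=F$ for $s\geq s_*$. By \eqref{eq:energy},
\begin{equation}\label{eq:window}
a_s(u_\nu)\geq a_1\qquad\text{for }s_*\leq s\leq\nu .
\end{equation}
Using \eqref{eq:energy} again, with $s_0=-\infty$, we see that the energy of $u_\nu$ on $D_\nu$ is bounded independently of $\nu$. On this disc $u_\nu$ solves \eqref{eq:floer} for $G$. By Lemma \ref{lem:limit} (1) all the $u_\nu$ have their image in one compact set.

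We apply Gromov compactness \cite[Chap. 4 and 5]{MS} to the graphs. A subsequence converges in $C^\infty_{\mathrm{loc}}$, away from a finite set, to a smooth solution $u:\C\to E$ of the Floer equation for $G$. At each point $w$ of the finite set a non-constant connected tree of $J$-holomorphic spheres is attached to $u(w)$. This tree carries the area that concentrates at $w$, and it contains the limit points of $u_\nu(w)$. All these trees lie in $Z$. Hence bubbling occurs only at points of $u^{-1}(Z)$, and not at $0$. So $u(0)=q$.

If $s\geq s_*$ and $u(\partial D_s)$ avoids $Z$, then $a_s(u_\nu)=\cA_F(u_\nu(s,\cdot))$ converges to $a_s(u)$. Thus \eqref{eq:window} gives $a(u)\geq a_1$.

\textbf{Step 2: Condition $(\ast)$.}
Let $w\in u^{-1}(Z)$, and let $\Delta$ be a small closed disc around $w$ containing no other point of $u^{-1}(Z)$. Let $\delta\geq0$ be the area of the tree at $w$, with $\delta=0$ if there is none. Applying \eqref{eq:stokes} to $u_\nu|_\Delta$ and $u|_\Delta$ we get
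\[
m_w(u)=\delta+\lim_{\nu\to\infty}\sum_{w'\in\Delta}m_{w'}(u_\nu).
\]
If $\delta>0$, the tree contains a non-constant sphere through $u(w)$, of area at most $\delta\leq m_w(u)$. If $\delta=0$, then $u_\nu\to u$ uniformly on $\Delta$, and there are points $w_\nu\to w$ with $0<m_{w_\nu}(u_\nu)\leq m_w(u)$. Each $u_\nu(w_\nu)$ lies on a non-constant sphere of area at most $m_w(u)$. By Gromov compactness in $W$, so does their limit $u(w)$.
\end{proof}

\subsection{Existence}

We first state what we need about relative Gromov--Witten invariants. Let $Y$ be a closed symplectic manifold, $\Sigma\subset Y$ a closed symplectic submanifold of codimension two with normal bundle $\cN$, and $B\in H_2(Y;\Z)$ a non-zero class with $B\cdot\Sigma=0$. We consider tame almost complex structures $I$ on $Y$ which, near $\Sigma$, are induced by an almost complex structure on $\Sigma$ and a Hermitian connection on $\cN$.

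For $d\geq0$ let $Y_d$ be obtained by attaching to $Y$ a chain of $d$ copies of $\mathbb P(\cN\oplus\C)$. The infinity section of each copy is glued to the zero section of the previous one, and that of the first copy is glued to $\Sigma$. A genus zero \emph{relative stable map} in class $B$ is a stable holomorphic map from a connected nodal curve of genus zero to some $Y_d$ with the following properties.
\begin{itemize}
\item Its projection to $Y$ represents $B$.
\item It avoids the zero section of the last copy, or $\Sigma$ itself if $d=0$.
\item It meets the singular locus of $Y_d$ only at nodes. The two branches at such a node go to the two sides, with the same order of contact.
\end{itemize}

\begin{thm}[Li--Ruan \cite{LR}]\label{thm:LR}
There is a number $\mathrm{GW}_B^{Y,\Sigma}(\mathrm{pt})$ such that for every $I$ as above and every $y\in Y\setminus\Sigma$ the following hold.
\begin{enumerate}
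\item It is $0$ if no genus zero relative stable map in class $B$ passes through $y$.
\item It is $\pm1$ if exactly one passes through $y$, and this one is a regular embedded sphere in $Y\setminus\Sigma$ at which the evaluation map is transverse to $y$.
\end{enumerate}
\end{thm}

This number is the genus zero relative invariant with one point insertion and no relative marked point. Its construction is reviewed in \cite[Sec. 3.2]{HLR}. See \cite{CLSZ} for a construction by Kuranishi structures, and also \cite{IP}.

\begin{prop}\label{prop:existence}
For every datum $\cD=(J_W,G,q)$ for $F=0$ there is a $\cD$-plane $u$ with $a(u)\geq0$.
\end{prop}

\begin{proof}\

\textbf{Step 1: A non-zero invariant.}
Let $X:=\mathbb P(E\oplus\C)=E\cup Z_\infty$. The structure $J$ extends to $X$, and the section at infinity $Z_\infty$ is an almost complex submanifold whose normal bundle has first Chern class $[\omega]$. Equip $X$ with the symplectic form $\ud(f(r)\alpha)$, where $f'>0$, $f(r)=r$ near $r=1$, and $f(r)=\mathrm{const}-1/r$ for large $r$. This form tames $J$. Put
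\[
Y:=\CP^1\times X,\qquad\Sigma:=\CP^1\times Z,\qquad B:=[\CP^1\times\{q\}],\qquad y:=(0,q).
\]
Let $I_G$ be the almost complex structure on $Y$ that equals $J$ on $TX$ and satisfies $I_G\partial_s=\partial_t+X_{G_{s,t}}$. It is the product structure near $\Sigma$, near $\CP^1\times Z_\infty$ and near $\{0,\infty\}\times X$. The graph of a map $\CP^1\to X$ is $I_G$-holomorphic if and only if the map solves the Floer equation in \eqref{eq:floer}. If $\CP^1$ is given a large enough area, the product symplectic form tames $I_{\tau G}$ for all $\tau\in[0,1]$.

For the product structure $I_0$, a curve in class $B$ has constant projection to $X$. So the only relative stable map through $y$ is $\CP^1\times\{q\}$. It has trivial normal bundle and satisfies Theorem \ref{thm:LR} (2). Hence the invariant is non-zero, and some $I_G$-holomorphic relative stable map passes through $y$.

\textbf{Step 2: Its main component.}
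Project this map to $Y$. One component is the graph of a solution $u:\CP^1\to X$ of the Floer equation. The others are $J$-holomorphic spheres, possibly constant, in fibres $\{w\}\times X$.

A non-constant sphere that meets $Z_\infty$ has positive intersection number with it. This remains true if it is contained in $Z_\infty$, because the normal bundle is positive. The same holds for $u$, which is holomorphic near $Z_\infty$. The total intersection number is zero, and the connected image of the curve in $X$ contains $q$. So the curve avoids $Z_\infty$. All its non-constant fibre components then lie in $Z$, which forces $u(0)=q$. In particular the graph of $u$ is not contained in $\Sigma$, so it is a component mapped to $Y\subset Y_d$.

\textbf{Step 3: Condition $(\ast)$.}
A point $w\in u^{-1}(Z)$ is a node. The tree $T$ attached there projects into $\{w\}\times Z\subset\Sigma$, so all its components lie in the copies of $\mathbb P(\cN\oplus\C)$. Each of them is a non-zero meromorphic section of the pull-back of $\cN$, whose zeros and poles are nodes. When we add up the orders of all these zeros and poles, they cancel in pairs, except for the pole of order $m_w(u)$ at the node $w$. Therefore
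\[
-m_w(u)=\langle c_1(\cN),T\rangle=-\int_T\omega .
\]
The projection of $T$ to $W$ is thus a connected union of spheres, of total area $m_w(u)>0$, which contains $u(w)$. This proves $(\ast)$.

Finally \eqref{eq:stokes} with $S=\CP^1$ gives $a(u|_\C)=m_\infty(u)\geq0$.
\end{proof}

\section{The spectral selector}\label{sec:selector}

For $F\in\cH$ we define
\[
c(F):=\inf_{\cD}\ \sup\{a(u)\mid u\text{ is a $\cD$-plane}\},
\]
where $\cD$ runs over the data for $F$ and $\sup\emptyset=-\infty$.

\begin{prop}\label{prop:selector}
The map $c$ is real valued, and for all $F,F'\in\cH$:
\begin{enumerate}
\item $c(0)=0$;
\item $\int_0^1\min(F_t-F'_t)\,\ud t\leq c(F)-c(F')\leq\int_0^1\max(F_t-F'_t)\,\ud t$;
\item $c(F)\in\spec(F)$;
\item if $(F^\tau)_{\tau\in[0,1]}$ is a path in $\cH$, continuous for the uniform norm, and $\spec(F^\tau)$ does not depend on $\tau$, then $c(F^0)=c(F^1)$.
\end{enumerate}
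\end{prop}

\begin{proof}
Each supremum is less than $+\infty$ by \eqref{eq:energy}. Proposition \ref{prop:existence} gives $c(0)\geq0$. For a datum with $G=0$ all planes have $a(u)\leq0$, so $c(0)=0$.

If $a_0<c(F')$, the hypothesis of Proposition \ref{prop:compact} holds for every datum for $F$. Hence $c(F)\geq c(F')+\int_0^1\min(F_t-F_t')\,\ud t$. Taking $F'=0$ shows that $c$ is real valued, and exchanging $F$ and $F'$ gives (2).

Point (3) follows from Lemma \ref{lem:limit} (2), since the spectrum is closed. In (4) the function $\tau\mapsto c(F^\tau)$ is continuous by (2), and it takes its values in a nowhere dense set by (3) and Lemma \ref{lem:spectrum}.
\end{proof}

\begin{lem}\label{lem:commute}
Let $L,P\in\cH$. Suppose that $P$ is autonomous and that its flow preserves each $L_t$. Then, for smooth $b:\T^1\to\R$, the number $c(L+b(t)P)$ depends only on $\int_0^1b$.
\end{lem}

\begin{proof}
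Two functions with the same integral differ by the derivative $\gamma'$ of some $\gamma:\T^1\to\R$. Put $F^\tau:=L+(b+\tau\gamma')P$. The formula $x^\tau(t):=\phi_P^{\tau\gamma(t)}(x(t))$ gives a bijection from the $1$-periodic orbits of $F^0$ to those of $F^\tau$, and $P$ is constant along each of them. As $x^\tau$ is a critical point of $\cA_{F^\tau}$,
\[
\frac{\ud}{\ud\tau}\cA_{F^\tau}(x^\tau)=\int_0^1\gamma'(t)P(x^\tau(t))\,\ud t=0 .
\]
So Proposition \ref{prop:selector} (4) applies.
\end{proof}

\section{Contact capacity in closed prequantizations}\label{sec:capacity}

For each $N>3$ fix a smooth function $\chi_N:[1,+\infty)\to(0,+\infty)$ with $0\leq\chi_N'\leq1$, which equals $r$ on $[3,N]$ and is constant on $[1,2]$ and on $[N+1,+\infty)$. Fix also smooth functions $b_-,b_+:\T^1\to\R_{\geq0}$ of integral $1$, supported in $(0,\frac13)$ and in $(\frac23,1)$ respectively. For $K\in C_c^\infty(M\times(3,+\infty))$ and $j\in\N_{>0}$ put
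\[
F_{K,j,N}:=b_-(t)K+j\,b_+(t)\chi_N(r)\in\cH .
\]
For large $N$, its flow on $\{3\leq r\leq N\}$ first follows $K$ for time one and then makes $j$ turns around the fibres.

\begin{definition}
An open set $U\subset M$ is \emph{$j$-large} if for every $r_*\geq3$ there is $K\in C^\infty_c(U\times(r_*,+\infty))$ such that $c(F_{K,j,N})<0$ for all sufficiently large $N$. The \emph{contact capacity} of $U$ is
\[
C(U):=\sup\big(\{0\}\cup\{j\in\N_{>0}\mid U\text{ is $j$-large}\}\big)\in\N\cup\{+\infty\}.
\]
\end{definition}

\begin{thm}\label{thm:capacity}
The capacity $C$ has the following properties.
\begin{enumerate}
\item (monotonicity) If $U\subset U'$ then $C(U)\leq C(U')$.
\item (invariance) $C(\psi(U))=C(U)$ for all $\psi\in\conto(M,\xi)$.
\item (upper bound) $C(p^{-1}(V))\leq e(\overline V)$ for every open set $V\subset W$.
\item (lower bound) $C(p^{-1}(\Psi(B^{2n}(A))))\geq\lceil A\rceil-1$ for every symplectic embedding $\Psi:B^{2n}(A)\hookrightarrow W$.
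\end{enumerate}
\end{thm}

\begin{proof}[Proof of (1) and (2)]
Monotonicity is immediate. For invariance it is enough to show that $\psi(U)$ is $j$-large when $U$ is. Let $(\psi_\tau)_{\tau\in[0,1]}$ be a contact isotopy from the identity to $\psi$, with $\psi_\tau^*\alpha=e^{g_\tau}\alpha$. The diffeomorphisms
\[
\widetilde\psi_\tau(x,r):=(\psi_\tau(x),e^{-g_\tau(x)}r)
\]
of $M\times(0,+\infty)$ preserve $\lambda=r\alpha$. Let $\Lambda:=\max_{\tau,x}e^{|g_\tau(x)|}$. Given $r_*\geq3$, choose $K$ supported in $U\times(\Lambda r_*,+\infty)$ as in the definition, and put $K^\tau:=K\circ\widetilde\psi_\tau^{-1}$. For large $N$, each $K^\tau$ is supported in $\psi_\tau(U)\times(r_*,N)$.

We claim that $\spec(F_{K^\tau,j,N})$ does not depend on $\tau$. The region $\{3\leq r\leq N\}$ is invariant, and outside it the Hamiltonian does not depend on $\tau$. Inside it, a $1$-periodic orbit consists of a $1$-periodic orbit $x$ of $K^\tau$ followed by $j$ turns around a fibre. These turns contribute $jr-jr=0$ to the action, which is therefore $\cA_{K^\tau}(x)$. The orbits outside $\supp K^\tau$ have action $0$. Those inside are the images under $\widetilde\psi_\tau$ of the orbits of $K$ in $\supp K$, and they have the same actions because $\widetilde\psi_\tau^*\lambda=\lambda$. This proves the claim.

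Proposition \ref{prop:selector} (4) now gives $c(F_{K^1,j,N})=c(F_{K,j,N})<0$ for large $N$.
\end{proof}

Points (3) and (4) are proved in Sections \ref{sec:energy} and \ref{sec:lower}. We first derive the results of the introduction from them.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\psi\in\conto(M,\xi)$ is such a squeezing. Choose $A'\in(j,A)$ and put $U:=p^{-1}(\Psi(B^{2n}(A')))$. The set $Q:=p(\psi(\overline U))$ is a compact subset of $V$, so $e(Q)<j$. A map that displaces $Q$ also displaces a closed neighbourhood of it. Hence $Q$ has an open neighbourhood $V'$ with $e(\overline{V'})<j$. Theorem \ref{thm:capacity} gives the contradiction
\[
j\leq C(U)=C(\psi(U))\leq C(p^{-1}(V'))\leq e(\overline{V'})<j .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:arlove}]
The form $k\alpha$ descends to $M_k$ and makes it a prequantization of $(W,k\omega)$. By Theorem \ref{thm:main} it suffices to check that every compact subset of $\Psi_2(B^{2n}(A_2))$ has displacement energy less than $A_2$ for $\omega$. Such a set lies in $\Psi_2(B^{2n}(a))$ for some $a<A_2$. The disc $B^2(a)$ can be displaced inside a disc of area slightly more than $2a$, with energy slightly more than $a$. Do this in the first coordinate. The ball $B^{2n}(a)$ stays inside $B^{2n}(3A_2)$ during the isotopy, so the Hamiltonian can be cut off in $B^{2n}(A_2')$ without increasing its energy, as in \cite[Sec. 6.2]{Arl}.
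\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cylinder}]
Suppose that such an isotopy exists. After decreasing $A$ slightly, there is an integer $d>2j$ such that the ball and the support of the isotopy lie over $W\times B^2(d)$. View $B^2(d)$ as the complement of a point in a sphere of area $d$. Then $(M\times B^2(d),\alpha+\lambda_0)$ is an open subset of a prequantization of $W\times S^2$, to which the isotopy extends by the identity. Compact subsets of $W\times B^2(j)$ have displacement energy less than $j$. This contradicts Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Let $U$ be the lift of a closed symplectic ball of capacity greater than $1$. It can be smoothly isotoped into any neighbourhood of a fibre. This fibre bounds an embedded disc, as $M$ is simply connected and $\dim M\geq5$. So $U$ is contained in a smoothly embedded closed ball. Any compact subset of the standard $\R^{2n+1}$ can be moved into an arbitrarily small neighbourhood of the origin by a compactly supported contact isotopy. A squeezing of our ball would therefore give a squeezing of $U$ into the lift of a compact set of displacement energy less than $1$. This contradicts Theorem \ref{thm:main}.
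\end{proof}

\section{Capacity-energy inequality}\label{sec:energy}

The upper bound comes from the classical displacement argument for spectral selectors; see \cite{HZ} and \cite[Sec. 5]{Arl}.

\begin{proof}[Proof of Theorem \ref{thm:capacity} (3)]
Let $j>e(\overline V)$ be an integer, let $K\in C_c^\infty(p^{-1}(V)\times(3,+\infty))$, and let $N$ be so large that $r<N$ on $\supp K$. We show that $c(F_{K,j,N})\geq0$, so that $p^{-1}(V)$ is not $j$-large.

Choose a Hamiltonian $H$ on $W$ that displaces $\overline V$ with energy less than $j$. After adding a function of time and reparametrizing, we may assume that
\[
H\leq0,\qquad\int_0^1\min H_t\,\ud t>-j,\qquad H_t=0\ \text{ for }t\notin(\tfrac13,\tfrac23).
\]
Let $\eta\in C_c^\infty((1,+\infty))$ satisfy $0\leq\eta\leq\chi_N$ and $\eta(r)=r$ on $[3,N]$. Put $L_t:=\eta(r)\,H_t\circ p$. This Hamiltonian is non-positive and invariant under the circle action. Its flow preserves $r$ and covers the flow of $H$ on $\{3\leq r\leq N\}$. Consider
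\[
F^\tau:=\tau b_-(t)K+L+j\,b_+(t)\chi_N,\qquad\tau\in[0,1].
\]
Its time one map is $\phi^j_{\chi_N}\circ\phi_L^1\circ\phi_K^\tau$. It sends $\supp K$ over $\phi^1_H(V)$, so it has no fixed point in $\supp K$. An orbit that starts outside $\supp K$ does not depend on $\tau$, and neither does its action. Hence $\spec(F^\tau)$ is independent of $\tau$, and Proposition \ref{prop:selector} gives
\[
c(F_{K,j,N})\geq c(F^1)=c(F^0).
\]
Finally choose a smooth function $b:\T^1\to\R$ with $b(t)\geq-\min H_t$ and $\int_0^1b=j$. Then $L+b\chi_N\geq0$. By Lemma \ref{lem:commute}, $c(F^0)=c(L+b\chi_N)\geq0$.
\end{proof}

\section{Estimation of the capacity of a lifted ball}\label{sec:lower}

Point (4) of Theorem \ref{thm:capacity} follows from the next statement.

\begin{prop}\label{prop:lower}
Let $\Psi:B^{2n}(A)\hookrightarrow W$ be a symplectic embedding and $j<A$ a positive integer. Then $p^{-1}(\Psi(B^{2n}(A)))$ is $j$-large.
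\end{prop}

We will exhibit a Hamiltonian and a datum for which all planes have the same negative action. The main tool is a plurisubharmonic weight with a logarithmic pole over the centre of the ball, of the kind used to study Seshadri constants \cite{Dem}.

\begin{proof}
Identify the ball with its image, call its centre $o$, and put $\rho:=\pi|z|^2$. Choose $j<A_1<A_2<A$ and $0<\varepsilon<A_1-j$. Let $J_W$ be an $\omega$-compatible almost complex structure that is standard near $\{\rho\leq A_2\}$.

Over the ball we use coordinates $(z,\theta,r)$ on $E\setminus Z$ in which $\alpha=\ud\theta+\lambda_0$. Let $\partial_\vartheta$ generate the rotation $(z,\theta,r)\mapsto(e^{2\pi it}z,\theta,r)$, and let $\vartheta:=\lambda_0/\rho$ on $\{z\neq0\}$, so that $\vartheta(\partial_\vartheta)=1$. The rotation preserves $\lambda$, so its Hamiltonian is $\lambda(\partial_\vartheta)=r\rho$. Hence
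\[
P:=r(A_1-\rho)\qquad\text{satisfies}\qquad X_P=A_1R_\alpha-\partial_\vartheta .
\]

\textbf{Step 1: The Hamiltonian and the datum.}
Let $r_*\geq3$. Choose a smooth non-decreasing function $\kappa:\R\to\R_{\geq0}$ which vanishes on $(-\infty,A_1(r_*+1)]$ and equals a constant greater than $j(r_*+2)$ on $[A_1(r_*+2),+\infty)$. Choose a smooth function $g:[1,+\infty)\to[0,1]$ which equals $1$ on $[1,r_*+2]$, vanishes for large $r$, and satisfies $|g'|\max\kappa\leq\varepsilon$. Put
\[
K:=-\kappa(P)\,g(r)
\]
over the ball, and $K:=0$ elsewhere. On $\supp K$ the function $r$ is bounded and $P\geq A_1(r_*+1)$. So on $\supp K$ we have $r\geq r_*+1$ and $\rho\leq A_0$ for some $A_0\in(0,A_1)$. Thus $K$ has compact support in $p^{-1}(B^{2n}(A))\times(r_*,+\infty)$.

Let $N$ be any number with $r<N$ on $\supp K$, and put $F:=K+j\chi_N$. The function $K$ is invariant under the circle action, so two applications of Lemma \ref{lem:commute} give $c(F_{K,j,N})=c(F)$. We must show that $c(F)<0$.

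On the fibre $E_o$ over $o$, the function $F=j\chi_N(r)-\kappa(A_1r)g(r)$ is negative at $r=r_*+2$ and positive outside $\supp K$. Let $r_0$ be a point where it is minimal. As $\ud\rho=0$ at $o$, the circle
\[
\Gamma:=\{z=0,\ r=r_0\}
\]
consists of critical points of $F$, and $F$ is a negative constant on it. Take $q\in\Gamma$ and $\cD:=(J_W,\beta(s)F,q)$. We will show that every $\cD$-plane $u$ has $a(u)=F(q)$. This gives $c(F)\leq F(q)<0$.

For later use, note that
\begin{equation}\label{eq:XF}
X_F=\big(j\chi_N'-\kappa(P)g'\big)R_\alpha-\kappa'(P)\,g\,X_P,\qquad j\chi_N'-\kappa(P)g'\leq j+\varepsilon .
\end{equation}
The terms containing $\kappa$ or $\kappa'$ vanish except over $\{\rho\leq A_0\}$.

\textbf{Step 2: The weight.}
Let $f:[0,A)\to\R$ be smooth and non-decreasing, with $f(\rho)\geq\rho$ everywhere, $f=A_1$ on $[0,A_0]$, and $f(\rho)=\rho$ on $[A_2,A)$. On $E\setminus(Z\cup E_o)$ define
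\[
\mu:=\ud\theta+f(\rho)\vartheta,\qquad\Phi:=\ell-\frac1{4\pi}\int_\rho^{A_2}\frac{f(x)-x}{x}\,\ud x
\]
over $\{\rho\leq A_2\}$, and $\mu:=\alpha$, $\Phi:=\ell$ elsewhere. From \eqref{eq:ell} and $-\ud\rho\circ i=4\pi\lambda_0$ we get
\begin{equation}\label{eq:Phi}
-\ud\Phi\circ J=\mu,\qquad\Phi\leq\ell .
\end{equation}
The form $\ud\mu$ is the pull-back of a $2$-form $\omega'$ on $W\setminus\{o\}$, which equals $f'\ud\rho\wedge\vartheta+f\,\ud\vartheta$ in the ball and $\omega$ outside. Here $\ud\vartheta$ is the pull-back of a Fubini--Study form by $z\mapsto[z]\in\CP^{n-1}$; it is zero if $n=1$. So $\omega'$ is non-negative on $J_W$-complex lines, and $\omega'=A_1\ud\vartheta$ on $\{0<\rho\leq A_0\}$.

Finally $\mu(R_\alpha)=1$, and $\mu(X_P)=A_1-f(\rho)$ vanishes where $\rho\leq A_0$. By \eqref{eq:XF},
\begin{equation}\label{eq:slope}
\mu(X_F)\leq j+\varepsilon<A_1 .
\end{equation}

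\textbf{Step 3: Every plane lies in $E_o$.}
Let $u$ be a $\cD$-plane and $v:=p\circ u$. By \eqref{eq:XF}, $v$ is $J_W$-holomorphic outside $v^{-1}(\{\rho\leq A_0\})$. On $v^{-1}(\{\rho<A_2\})$, where we see it as a map to $\C^n$, it satisfies
\[
\partial_sv+i\partial_tv=-2\pi\,\beta(s)\,\big(\kappa'(P)g\big)(u)\cdot v .
\]
The coefficient is a smooth scalar function that vanishes near $w=0$. Solving a scalar $\bar\partial$-equation, we can write locally $v=e^\gamma\widetilde v$, where $\gamma$ is a smooth complex function and $\widetilde v$ is a holomorphic map to $\C^n$. This has two consequences. First, $[v]$ is holomorphic where it is defined, so $v^*\omega'\geq0$ on all of $\C\setminus v^{-1}(o)$. Second, either $v\equiv o$, or $v^{-1}(o)$ is discrete and $v$ vanishes to a finite order $d_w\geq1$ at each of its points.

Suppose that we are in the second case, and put $d_w:=0$ if $v(w)\neq o$. Near any point $w_0\in\C$, the form $u^*\mu$ and the function $\Phi\circ u$ are equal, up to smooth terms, to
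\[
\frac{A_1d_{w_0}+m_{w_0}(u)}{2\pi}\,\ud\arg(w-w_0)\qquad\text{and}\qquad\frac{A_1d_{w_0}+m_{w_0}(u)}{2\pi}\,\log|w-w_0| .
\]
In particular $h(s):=\int_0^1\Phi(u(s,t))\,\ud t$ is continuous. For $s$ outside a discrete set, $u(\partial D_s)$ avoids $Z\cup E_o$. Since $d_0\geq1$, Stokes' theorem gives for such $s$
\[
\int_{\partial D_s}u^*\mu=\int_{D_s}v^*\omega'+\sum_{w\in D_s}\big(A_1d_w+m_w(u)\big)\geq A_1 .
\]
By \eqref{eq:floer} and \eqref{eq:Phi} we have $\partial_s(\Phi\circ u)=\mu(\partial_tu)-\beta(s)\mu(X_F)$. With \eqref{eq:slope} we obtain
\[
h'(s)\geq A_1-j-\varepsilon>0 .
\]
So $h(s)\to+\infty$. This is impossible, because $\Phi\leq\ell$ and $u$ has relatively compact image. Hence $v\equiv o$.

\textbf{Step 4: Every plane avoids $Z$.}
Suppose that $u(w_0)\in Z$. By $(\ast)$, a non-constant $J_W$-holomorphic sphere of area at most $m_{w_0}(u)$ passes through $o$. By the monotonicity inequality for holomorphic curves through the centre of a standard ball \cite{Gro}, its area is at least $A_2$. So $m_{w_0}(u)\geq A_2$.

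On $E_o\setminus Z$ we have $\alpha=\ud\theta$. There we also have $\alpha(X_P)=A_1$, so \eqref{eq:XF} and $\kappa'g\geq0$ give $\alpha(X_F)\leq j+\varepsilon$. We repeat the computation of Step 3 with $(\ell,\alpha)$ in place of $(\Phi,\mu)$. For large $s$ outside a discrete set,
\[
\frac{\ud}{\ud s}\int_0^1\ell(u(s,t))\,\ud t\ \geq\ \sum_{w\in D_s}m_w(u)-j-\varepsilon\ \geq\ A_2-j-\varepsilon>0 .
\]
This again contradicts the relative compactness of the image.

\textbf{Step 5: Computation of the action.}
The map $u$ now takes its values in $E_o\setminus Z\simeq\C^*$. So $u=e^{2\pi\zeta}q$ for a smooth function $\zeta:\C\to\C$ with $\zeta(0)=0$. On $E_o\setminus Z$ we have $X_F=\varphi(\ell-\ell(q))R_\alpha$ for a smooth function $\varphi$, and $\varphi(0)=0$ because $\Gamma$ is critical. Equation \eqref{eq:floer} becomes
\[
\partial_s\zeta+i\partial_t\zeta=-\beta(s)\,\varphi(\operatorname{Re}\zeta).
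\]
The right-hand side is $\operatorname{Re}\zeta$ times a smooth function that vanishes near $w=0$. By the similarity principle \cite[Sec. 2.3]{MS}, either $\zeta\equiv0$, or the zeros of $\zeta$ are isolated and have positive index.

In both cases $\operatorname{Re}\zeta$ vanishes somewhere on each circle $\partial D_s$. Otherwise $\zeta|_{\partial D_s}$ would have winding number zero, although $\zeta(0)=0$. So every loop $u(s,\cdot)$ meets $\Gamma$, and the periodic orbit $x$ given by Lemma \ref{lem:limit} (2) meets $\Gamma$ too. Since $\Gamma$ consists of critical points of $F$, the orbit $x$ is constant. Therefore $a(u)=\cA_F(x)=F(q)$.
\end{proof}

This completes the proofs of Theorems \ref{thm:capacity} and \ref{thm:main}.

\begin{rem}\label{rem:absolute}
Condition $(\ast)$ was used only in Step 4. When $j<k$ in Corollary \ref{cor:arlove}, which covers the conjecture of \cite{Arl}, it can be avoided. Lift the contact isotopy of $M_k$ to $M$, replace the integer $j$ by $j/k<1$ in Sections \ref{sec:capacity} to \ref{sec:lower}, and delete $(\ast)$ from Definition \ref{def:plane}. The lifted isotopy commutes with $\phi_\alpha^{j/k}$, so $\widetilde\psi_\tau$ still matches periodic orbits and actions in the proof of invariance. Step 4 holds for small $\varepsilon$ because $m_{w_0}(u)\geq1>j/k+\varepsilon$. Proposition \ref{prop:existence} then needs only the ordinary Gromov--Witten invariant \cite{FO,HS} of the class $B$.
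\end{rem}

\end{document}
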